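\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
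\newcommand{\Ks}{K^{\mathrm{sep}}}
\newcommand{\Es}{E^{\mathrm{sep}}}
\newcommand{\hh}{\widehat{h}}

\begin{document}
\title[Isogeny orbits in positive characteristic]{Unlikely intersections with isogeny orbits in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Mordell--Lang theorem for isogeny orbits in characteristic $p$. Let $A_0$ be an abelian variety with no isotrivial factor and no factor of type IV, and let $\Gamma$ be the prime-to-$p$ division group of a finitely generated subgroup of $A_0$. Isogenies of degree prime to $p$ carry $\Gamma$ into the fibers of an abelian scheme of maximal variation, whose base may have any dimension. We show that a subvariety in which these images are Zariski dense is generically a translate of an abelian subvariety by a torsion point plus a constant point. For finitely generated groups, factors of type IV are allowed. For powers of an elliptic curve we treat isogenies of every degree, and find that closures of Frobenius orbits are the only further exceptions. The proof combines a uniform height bound, obtained from the model theory of separably closed fields, with Kummer theory.
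\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\Omega$ be an algebraically closed field of characteristic $p>0$ and let $\pi:\cA\to S$ be an abelian scheme over a variety $S$ over $\Omega$. A variety over an algebraically closed field is identified with its set of points over that field, and subvarieties are closed. We suppose that $\cA$ has \emph{maximal variation}: no abelian variety is isomorphic to infinitely many of the fibers $\cA_s$. Examples are the non-isotrivial abelian schemes over irreducible curves and the universal families over fine moduli spaces of principally polarized abelian varieties.

Given an irreducible subvariety $\cV\subset\cA$, we write $\xi$ for the generic point of $\pi(\cV)$, taken with values in an algebraic closure of its function field. Let $\Tr:\cA_\xi^{\mathrm{tr}}\to\cA_\xi$ be Chow's trace relative to $\Omega$ (see \cite{Con06}).

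Fix a non-zero abelian variety $A_0$ over $\Omega$. It has \emph{no isotrivial factor} if none of its simple factors is isogenous to an abelian variety defined over $\Fpb$. An isogeny of degree prime to $p$ is called a \emph{$p'$-isogeny}. A subgroup $\Gamma\subset A_0$ has \emph{finite $p'$-rank} if
\[ \Gamma\subset\{x\in A_0;\ nx\in\Z\gamma_1+\cdots+\Z\gamma_r\text{ for some $n$ prime to $p$}\} \]
for suitable $\gamma_1,\dots,\gamma_r\in A_0$. Its \emph{isogeny orbit} is
\[ \cA_\Gamma=\{\phi(x);\ x\in\Gamma,\ s\in S,\ \phi:A_0\to\cA_s\text{ a $p'$-isogeny}\}. \]
We begin with a case of our main result that is easy to state.

\begin{thm}\label{thm:first}
Suppose that $A_0$ has no isotrivial factor and no simple factor of type IV in Albert's classification. Let $\Gamma\subset A_0$ have finite $p'$-rank. Let $\cV\subset\cA$ be an irreducible subvariety in which $\cV\cap\cA_\Gamma$ is Zariski dense. Then every irreducible component of $\cV_\xi$ is a translate of an abelian subvariety of $\cA_\xi$ by a point of
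\[ (\cA_\xi)_{\mathrm{tors}}+\Tr\big(\cA_\xi^{\mathrm{tr}}(\Omega)\big). \]
\end{thm}

The hypothesis on $A_0$ holds if $\End(A_0)=\Z$, and also if $A_0$ is a product of elliptic curves with transcendental $j$-invariants. The dimensions of $S$ and $\cV$ and the rank of $\Gamma$ are arbitrary. Nothing is assumed about the Newton polygon of $A_0$.

In characteristic zero, this conclusion is the part of the Andr\'e--Pink--Zannier conjecture that concerns the fibers; see \cite{Pin05}, \cite{Gao17} and, for the form used here, Conjecture 1.2 in \cite{Dil20}. Gao \cite{Gao17} and Dill \cite{Dil21} treated curves, and Gao treated torsion points. Dill \cite{Dil20} allowed $\dim\cV$ and the rank to be arbitrary at the same time, in fibered powers of an elliptic scheme. Building on this and on joint work with Yafaev \cite{RY26}, Richard \cite{Ric26} has recently given a proof of the conjecture for the universal abelian variety over $\overline{\Q}$.

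In characteristic $p$, the case of a single fiber is part of the Mordell--Lang conjecture as formulated by Abramovich and Voloch \cite{AV92} and proved by Hrushovski \cite{Hru96}. We know of no earlier version in which the fiber varies. The proofs in \cite{Dil20} and \cite{Ric26} rest on Vojta's method and on counting points in a complex uniformization, and neither tool carries over.

We keep two features of \cite{Dil20}: the reduction to non-degenerate subvarieties, and the central role of a height bound that is uniform over all isogenous fibers. Our bound, Theorem \ref{thm:height}, has a different source. Let $x=\phi(\gamma)$ be a point of the orbit. The class of $x$ modulo $p^m$ is determined by the class of $\gamma$ and by the restriction of $\phi$ to an infinitesimal neighbourhood of the origin. Although $\deg\phi$ is unbounded, this restriction has bounded height (Lemma \ref{lem:jets}). Hrushovski's theorem, applied to an ultraproduct of the fibers, shows that the class determines $x$ on $\cV$ up to finitely many choices. This bounds the height of $x$, and also its degree over the field of definition of the isogeny class. The use of differential algebra for a fixed abelian variety goes back to Buium \cite{Bui92} and Hrushovski; the new point is the uniformity in the isogeny. Since the bounds do not grow with $\deg\phi$, no point counting is needed. We conclude by Kummer theory, in the manner of Ribet \cite{Rib79} and Hindry \cite{Hin88}.

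Factors of type IV matter only in this last step. We say that $A_0$ \emph{has homotheties} if, for one (equivalently, for every) finitely generated field of definition $K$, some element of $\Gal(\Ks/K)$ acts on all torsion points of order prime to $p$ as multiplication by an integer $a>1$. This holds in the absence of factors of type IV (Lemma \ref{lem:homothety}), but not in general \cite{Zar07}. Our main result is the following.

\begin{thm}\label{thm:main}
Suppose that $A_0$ has no isotrivial factor. Let $\Gamma\subset A_0$ be a subgroup, and assume that
\begin{enumerate}[label=(\alph*)]
\item $\Gamma$ is finitely generated, or
\item $\Gamma$ has finite $p'$-rank and $A_0$ has homotheties.
\end{enumerate}
Then the conclusion of Theorem \ref{thm:first} holds for every irreducible subvariety $\cV\subset\cA$ in which $\cV\cap\cA_\Gamma$ is Zariski dense.
\end{thm}

It implies that isogeny classes and groups of finite rank are independent of each other; compare \cite{Bal20} in characteristic zero. Let $\cU\to\cM$ be the universal family described in Section \ref{sec:prelim}.

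\begin{cor}\label{cor:product}
Let $A_0$ and $A_1$ be abelian varieties with no isotrivial factor and no factor of type IV, and let $\Gamma\subset A_1$ have finite $p'$-rank. Let $\cV\subset\cM_\Omega\times A_1$ be an irreducible subvariety. If the points $(s,x)\in\cV$ such that $x\in\Gamma$ and $\cU_s$ is $p'$-isogenous to $A_0$ are Zariski dense in $\cV$, then $\cV$ is the product of a subvariety of $\cM_\Omega$ and a translate of an abelian subvariety of $A_1$.
\end{cor}

Three hypotheses of Theorem \ref{thm:main} cannot be dropped. The diagonal in the constant family $A_0\times A_0\to A_0$ shows the need for maximal variation. Isotrivial factors must be excluded because of Frobenius orbits on curves defined over $\Fpb$. The same orbits, taken in the total space of a family, give counterexamples once inseparable isogenies are admitted.

In the setting of \cite{Dil20} we can show that inseparability causes no other exceptions. Let $\cE\to Y$ be the universal elliptic curve over the modular curve over $\Fp$ with full level $N\geq3$, where $p\nmid N$. Let $\cE^g$ be its $g$-th fibered power, and let $\Fr$ be the bijection of $\cE^g(\Omega)$ that raises all coordinates to the $p$-th power.

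\begin{thm}\label{thm:all}
Let $E_0$ be an elliptic curve over $\Omega$ with $j(E_0)\notin\Fpb$, and let $\Gamma\subset E_0^g$ have finite $p'$-rank. Let $\cV\subset\cE^g_\Omega$ be an irreducible subvariety. Suppose that the images of $\Gamma$ under all isogenies $E_0^g\to\cE_s^g$, of any degree, meet $\cV$ in a Zariski dense set. Then one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $\cV$ is a translate of an abelian subvariety of a fiber.
\item $\cV$ dominates a component of $Y_\Omega$, and $\cV_\xi$ is a union of translates of abelian subvarieties by torsion points.
\item $\cV$ is the Zariski closure of $\bigcup_{i\geq0}\Fr^{di}(Z)$ for some $d\geq1$ and some $Z$ as in (i).
\end{enumerate}
\end{thm}

Every irreducible curve in $\cE^g$ that is defined over $\Fpb$ and does not lie in a fiber occurs in (iii), for suitable $E_0$ and $\Gamma$.

We leave two questions open. We do not describe the base $\pi(\cV)$, and we do not know whether homotheties are really needed in Theorem \ref{thm:main}(b).

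Section \ref{sec:prelim} collects the background, and Section \ref{sec:reduction} reduces Theorem \ref{thm:main} to non-degenerate subvarieties of the universal family. The height bound is proved in Section \ref{sec:heights} and the Kummer theory is carried out in Section \ref{sec:kummer}. Sections \ref{sec:proof} and \ref{sec:all} complete the proofs. Appendix \ref{sec:appendix} states the form of Hrushovski's theorem that we use.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection*{Abelian varieties}
We use the following facts.
\begin{enumerate}[label=(A\arabic*)]
\item Homomorphisms between abelian varieties over a field are defined over its separable closure (Chow, see \cite{Con06}). They are defined over the field itself if the $N$-torsion of both varieties is rational for some $N\geq3$ prime to $p$ \cite{Sil92}.
\item An abelian variety has only finitely many abelian subvarieties up to automorphism \cite{LOZ96}.
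\item Let $A$ be an abelian variety over a finitely generated field $K$ of characteristic $p$. The group $A(K)$ is finitely generated (Lang--N\'eron). Up to $K$-isomorphism, only finitely many abelian varieties are $p'$-isogenous to $A$ over $K$. For $\ell\neq p$, the Galois module $T_\ell A\otimes\Q_\ell$ is semisimple with commutant $\End_K(A)\otimes\Q_\ell$. The last two statements are due to Zarhin and Mori, see \cite{Zar14}.
\end{enumerate}

Fix $N\geq3$ prime to $p$. Let $\cM$ be the moduli scheme over $\Fp$ of principally polarized abelian varieties of a given dimension with level $N$ structure. Let $\pi:\cU\to\cM$ be the universal family and $\rho_s$ the polarization of $\cU_s$. There is a projective compactification $\overline{\cM}$ over which $\cU$ extends to a semi-abelian scheme $\cG$. A power $\omega^{\otimes b}$ of the Hodge line bundle of $\cG$ is generated by global sections that define an immersion of $\cM$. See \cite[IV.6.7, V.2.5, V.5.8]{FC90}.

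\subsection*{Heights}
Let $K$ be an infinite finitely generated field of characteristic $p$. Fix a normal projective model of $K$ with an ample class. For each prime divisor $v$ of the model, choose an extension $w_v$ to $\Ks$ of the associated normalized valuation. If $K'/K$ is finite and separable and $x=[x_0:\dots:x_n]\in\mathbb{P}^n(K')$, put
\[ h(x)=-\frac1{[K':K]}\sum_v\deg(v)\sum_{\sigma:K'\to\Ks}\min_i w_v(\sigma x_i). \]
A tuple in $(\Ks)^n$ is regarded as a point of $\mathbb{P}^n$. A quasi-projective $K$-variety receives a height from an immersion, and a change of immersion changes $1+h$ by a bounded factor.

For $x\in\cU(\Ks)$ above $s$, we write $\hh(x)=\langle x,\rho_s(x)\rangle$ for the N\'eron--Tate height. Tate's telescoping argument, applied to the duplication formulae of $\cU$, gives
\begin{equation}\label{eq:tate}
\hh(x)\leq C(1+h(x))
\end{equation}
with $C$ independent of $x$; see \cite{Sil83}. For a polarized abelian variety $A$ over $K$, the N\'eron--Tate height is positive definite on $A(K)\otimes\R$, because the constant field of $K$ is finite \cite[Chapter 6]{Lan83}.

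\subsection*{Separably closed fields}
Fix a separating transcendence basis $t=(t_1,\dots,t_\delta)$ of $K/\Fp$. It is a $p$-basis of every separable algebraic extension of $K$, and of every ultrapower of $\Ks$. In each of these fields we can write uniquely
\[ x=\sum_{i\in\{0,\dots,p-1\}^\delta}\lambda_i(x)^p\,t^i. \]
The maps $\lambda_i$ are additive and satisfy $\lambda_i(y^px)=y\lambda_i(x)$. The field generated over $K$ by some elements and all their iterated images under the $\lambda_i$ is stable under the $\lambda_i$.

The theory of separably closed fields with a named finite $p$-basis is model complete \cite{Del98}. This gives:
\begin{enumerate}[label=(A\arabic*),start=4]
\item Let $F$ be an ultrapower of $\Ks$, and let $E\subset F$ be a subfield that contains $K$ and is stable under the $\lambda_i$. Then $\Es$ is an elementary substructure of $F$. In particular, a finite subset of $F^n$ that is definable over $\Es$ is contained in $(\Es)^n$.
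\end{enumerate}

\section{Reduction to the non-degenerate case}\label{sec:reduction}
We first replace $\Gamma$ by something functorial. Let $B\subset A_0^r$ be an abelian subvariety, and let $\gamma\in B$ be a point such that $\Z\gamma$ is Zariski dense in $B$. For an abelian variety $A$ over an algebraically closed extension of $\Omega$, put
\begin{align*}
\Lambda(A)&=\{f(\gamma);\ f\in\Hom(B,A)\},\\
\Lambda'(A)&=\{x\in A;\ nx\in\Lambda(A)\text{ for some $n$ prime to $p$}\}.
\end{align*}
Homomorphisms preserve these groups, and $f$ is determined by $f(\gamma)$. Let $\cA_\Lambda$ and $\cA_{\Lambda'}$ be the unions of the groups $\Lambda(\cA_s)$ and $\Lambda'(\cA_s)$ over those $s$ for which $\cA_s$ is $p'$-isogenous to $A_0$.

We call an irreducible subvariety $\cV\subset\cA$ \emph{non-degenerate} if the irreducible components of $\cV_\xi$ have finite stabilizers. The next lemma follows the proof of \cite[Lemma 3.4]{Dil20}.

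\begin{lem}\label{lem:injective}
If $\cV$ is non-degenerate, there are a prime $\ell\neq p$ and a dense open subset $\cW\subset\cV$ on which multiplication by $\ell$ is injective.
\end{lem}

\begin{proof}
Only finitely many points of $\cA_\xi$ translate some component of $\cV_\xi$ onto some component of $\cV_\xi$. Choose $\ell$ so that none of them has order $\ell$. The complement $\mathcal{T}$ of the zero section in $\cA[\ell]$ is finite over $S$, so $\cV+\mathcal{T}$ is closed. It does not contain $\cV$, because the components of $\cV_\xi$ all have the same dimension. Take $\cW=\cV\setminus(\cV+\mathcal{T})$.
\end{proof}

The following statement will be proved in Section \ref{sec:proof}.

\begin{prop}\label{prop:core}
Suppose that $A_0$ has no isotrivial factor, and let $\cV\subset\cU_\Omega$ be non-degenerate. Assume that $\cV\cap\cU_\Lambda$ is dense in $\cV$, or that $A_0$ has homotheties and $\cV\cap\cU_{\Lambda'}$ is dense in $\cV$. Then $\cV_\xi$ is finite, and each of its points has a positive multiple in $\Lambda(\cU_\xi)$.
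\end{prop}

\begin{prop}\label{prop:reduction}
Proposition \ref{prop:core} implies Theorem \ref{thm:main}.
\end{prop}

\begin{proof}
Let $B$ be the identity component of the Zariski closure of $\Z(\gamma_1,\dots,\gamma_r)$ in $A_0^r$, where in case (a) the $\gamma_i$ generate $\Gamma$. Choose $e\geq1$ with $\gamma=e(\gamma_1,\dots,\gamma_r)\in B$. Then $e\cA_\Gamma\subset\cA_\Lambda$ in case (a) and $e\cA_\Gamma\subset\cA_{\Lambda'}$ in case (b).

We will show that each component of $\cV_\xi$ is a translate of an abelian subvariety by a point that has a positive multiple in $\Lambda(\cA_\xi)$. This suffices, because $B(\Omega)$ is divisible and every homomorphism $B\to\cA_\xi$ factors through the trace. The assertion for $e\cV$ implies the one for $\cV$. So we may assume that $\cV\cap\cA_\Lambda$, respectively $\cV\cap\cA_{\Lambda'}$, is dense in $\cV$, and that $S=\pi(\cV)$.

The components of $\cV_\xi$ are conjugate, so it is enough to treat one. We may therefore make a dominant quasi-finite base change and replace $\cV$ by a component of its pull-back that dominates it. After doing so, $\cV_\xi$ is irreducible, and the identity component of its reduced stabilizer extends to an abelian subscheme $\mathcal{B}\subset\cA$ with quotient $\cA'$. The image $\cV'\subset\cA'$ of $\cV$ is non-degenerate, and $\cV_\xi$ is the preimage of $\cV'_\xi$. The map $\cA_\xi\to\cA'_\xi$ has a section up to isogeny and is surjective on torsion points. Hence it suffices to prove the assertion for $\cV'$.

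Let $\phi:A_0\to\cA_s$ be a $p'$-isogeny. It is \'etale, so the identity component of $\phi^{-1}(\mathcal{B}_s)$ is an abelian subvariety. The quotient of $A_0$ by it is $p'$-isogenous to $\cA'_s$. By (A2), one such quotient $A_0'$ accounts for a dense set of our points. Embed $\cA'$ as a factor of
\[ \cA''=\big(\cA\times_S\cA'\times_S\cA^\vee\times_S\cA'^\vee\big)^4, \]
and replace $A_0$ by $(A_0\times A_0'\times A_0^\vee\times A_0'^\vee)^4$. The latter has the same simple factors as $A_0$, so it satisfies the same hypotheses.

By Zarhin's trick, after another base change $\cA''$ is the pull-back of $\cU$ under a morphism $S\to\cM_\Omega$. Along a fiber of this morphism, all $\cA_s$ are abelian subvarieties of a single abelian variety. So the morphism is quasi-finite, by (A2) and maximal variation. The closure of the image of $\cV'$ in $\cU_\Omega$ therefore has $\cV'_\xi$ as a component of its geometric generic fiber. It is non-degenerate, and Proposition \ref{prop:core} gives the assertion for $\cV'$.
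\end{proof}

\section{Height bounds}\label{sec:heights}
In this section $A_0$ has no isotrivial factor. Let $K\subset\Omega$ be a finitely generated field over which $A_0$, $B$, $\gamma$, the points of $A_0[N]$ and the $N$-th roots of unity are defined. Then $K$ is infinite, and $A_0$ has semi-abelian reduction at every $v$.

Let $K_\infty$ be generated over $K$ by the torsion points of $A_0$ of order prime to $p$. Let $L\subset K_\infty$ be the fixed field of the automorphisms that act on these points by a scalar. Both fields are Galois over $K$. They are unramified at the places of good reduction. They are tamely ramified at the other places, since inertia acts unipotently on each Tate module.

\begin{lem}\label{lem:rational}
Let $s\in\cM(\Omega)$ and let $\phi:A_0\to\cU_s$ be a $p'$-isogeny. Then $s$, $\phi$ and all homomorphisms $B\to\cU_s$ are defined over $L$.
\end{lem}

\begin{proof}
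Scalars preserve $\ker\phi$, so $A_0/\ker\phi$ is defined over $L$. An element of $\Gal(\Ks/L)$ acts on the prime-to-$p$ torsion of this quotient by the same scalar as on $A_0$. That scalar is $1$ modulo $N$. So the $N$-torsion of the quotient and of its dual is $L$-rational. By (A1), the polarization and the homomorphisms from $B$ are $L$-rational too.
\end{proof}

We allow the subvariety to move in a family, which will be needed in Section \ref{sec:all}.

\begin{thm}\label{thm:height}
Let $\ell\neq p$ be a prime. Let $\cW\subset\cU\times\mathbb{A}^\nu$ be a constructible set, defined over $K$, such that multiplication by $\ell$ is injective on $\cW_\theta$ for every $\theta\in\Omega^\nu$. There is a constant $C$ such that
\[ [L(x):L]\leq C\qquad\text{and}\qquad\hh(x)\leq C(1+h(\theta)) \]
for all $\theta\in K^\nu$ and all $x\in\cW_\theta\cap\cU_{\Lambda'}$.
\end{thm}

The statement makes sense because $\cU_{\Lambda'}\subset\cU(\Ks)$, by Lemma \ref{lem:rational}. The proof needs three more lemmas.

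\begin{lem}\label{lem:lambda}
There is a constant $C$ such that $h(\lambda_i(x))\leq h(x)+C$ for all $x\in L$ and all $i$.
\end{lem}

\begin{proof}
Fix $v$ and put $w=w_v$. Let $\cO_v\subset K$ be the valuation ring and $\varpi$ a uniformizer. Since $\cO_v$ is finite over $\cO_v^p$, there is $c_v\geq0$ with $w(\lambda_i(z))\geq-c_v$ for all $z\in\cO_v$. For all but finitely many $v$, the $t_j$ are \'etale coordinates at $v$ and we can take $c_v=0$. The strict henselization $\cO^{\mathrm{sh}}$ is generated by $\cO_v$ over its own $p$-th powers, so the same bound holds on $\cO^{\mathrm{sh}}$.

Let $z\in L$ with $w(z)\geq0$. By tameness, $z\in\cO^{\mathrm{sh}}[\varpi^{1/e}]$ for some $e$ prime to $p$, with $e=1$ at places of good reduction. For $j\geq0$ we can write $j=pa+eb$ with $0\leq b<p$, and then $a\geq-e$. Thus $\varpi^{j/e}=(\varpi^{a/e})^p\varpi^b$ with $w(\varpi^{a/e})\geq-1$. After increasing $c_v$ by $1$ at the places of bad reduction, we get $w(\lambda_i(z))\geq-c_v$.

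If $x\in L$ and $w(x)<0$, then $\lambda_i(x)=x\lambda_i(x^{1-p})$. Hence in all cases
\[ w(\lambda_i(x))\geq\min\{0,w(x)\}-c_v. \]
The $\lambda_i$ commute with the Galois action. Summing over the conjugates of $x$ and over $v$ gives the lemma.
\end{proof}

Fix $j\geq1$. Let $P_0=\cO_{A_0,0}/\mathfrak{m}^{j+1}$, a finite-dimensional $K$-algebra. Let $\cP=\cO_\cG/\mathcal{I}^{j+1}$, where $\mathcal{I}$ is the ideal of the zero section; this is a vector bundle on $\overline{\cM}$. Let $\cH_j$ be the quasi-projective $K$-variety of pairs that consist of a point $s\in\cM$ and a linear map from the fiber $\cP_s$ to $P_0$. A $p'$-isogeny $\phi:A_0\to\cU_s$ defines a point $(s,\phi^*)\in\cH_j(L)$.

\begin{lem}\label{lem:jets}
For fixed $j$, the height of $(s,\phi^*)$ is bounded independently of $s$ and $\phi$.
\end{lem}

\begin{proof}
Let $K'\subset L$ be a finite extension of $K$ over which $s$ and $\phi$ are defined, and let $w$ be a valuation of $K'$ extending $v$. The point $s$ extends to an $\cO_w$-point of $\overline{\cM}$. The pull-back of $\cG$ is the identity component of the N\'eron model of $\cU_s$. Likewise, the identity component of the N\'eron model of $A_0$ over $\cO_w$ comes by base change from $\cO_v$ \cite[Section 7.4]{BLR90}. The isogeny $\phi$ extends to these models. The extension is \'etale, since it divides multiplication by an integer prime to $p$. Therefore $\phi^*$ identifies the natural lattices in $\cP_s$ and $P_0\otimes K'$, and also those in the two Hodge lines.

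Use $\phi^*$ and a fixed generator of the Hodge line of $A_0$ to regard the values at $s$ of generating sections of $\omega^{\otimes b}$ as elements of $K'$. The least valuation of these elements depends only on $v$, and it is zero for almost all $v$. So $s$ has bounded height.

Now choose sections $z_i$ of a very ample line bundle $\cO(1)$ that embed $\overline{\cM}$, such that $\cP(1)$ is generated by global sections $u_k$. Fix a $K$-basis of $P_0$. The $z_i(s)$, together with the coordinates of the images of the $u_k(s)$, define an immersion of $\cH_j$ into a projective space. By the first paragraph, the coordinates of $\phi^*(u_k(s))$ have valuation at least $\min_iw(z_i(s))-c_v$. Here $c_v$ compares the fixed basis with the lattice in $P_0$, and it vanishes for almost all $v$. So the height of $(s,\phi^*)$ exceeds that of $s$ by a bounded amount.
\end{proof}

Fix a non-principal ultrafilter on $\mathbb{N}$; ``almost all $n$'' refers to it. Let $F$ be the corresponding ultrapower of $\Ks$. It is separably closed and $\aleph_1$-saturated, with $p$-basis $t$. The subfield $k=\bigcap_mF^{p^m}$ is algebraically closed. Since $t$ is a $p$-basis and $k$ is perfect, $t$ is algebraically independent over $k$. Hence $k$ and $\Ks$ are algebraically independent over $\Fpb$.

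\begin{lem}\label{lem:trace}
Let $s_n\in\cM(L)$ be such that each $\cU_{s_n}$ is $p'$-isogenous to $A_0$, and let $s=(s_n)\in\cM(F)$. No non-zero abelian variety defined over $k$ admits a homomorphism with finite kernel to $\cU_s$.
\end{lem}

\begin{proof}
Suppose that $u:D\to\cU_s$ is such a homomorphism. By (A1) it is defined over $F$. Represent the finitely many coefficients that describe $D$ and $u$ by sequences. For almost all $n$ we obtain $u_n:D_n\to\cU_{s_n}$ over $\Ks$, with kernel of the same order as $\ker u$. For each fixed $m$, the variety $D_n$ is defined over the separably closed field $K_m=(\Ks)^{p^m}$ for almost all $n$.

Compose $u_n$ with a $p'$-isogeny $\cU_{s_n}\to A_0$. Let $D_n'$ be the quotient of $D_n$ by the prime-to-$p$ part of the kernel of the composite. Then $D_n'$ is defined over $K_m$ whenever $D_n$ is. It has an isogeny of bounded degree onto an abelian subvariety of $A_0$. By (A2), this subvariety is isomorphic to a fixed $A_1\neq0$ for almost all $n$.

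Give $D_n'$ the pull-back of a fixed polarization of $A_1$, and any level $N$ structure. Both are defined over $K_m$ whenever $D_n'$ is. As the degree of the polarization is bounded, we get points $y_n$ of one moduli scheme $\cM_1$ of finite type over $\Fp$, and $y=(y_n)$ lies in $\cM_1(k)$.

Let $Z\subset\cM_1$ be the set of polarized abelian varieties that admit an isogeny to $A_1$ compatible with the polarizations. The graphs of these isogenies have finitely many Hilbert polynomials, so $Z$ is constructible over $\Ks$. It contains almost all $y_n$, and hence $y$. Let $Z_1$ be the locus of $y$ over $\Fpb$. Since $k$ and $\Ks$ are independent, $y$ is a generic point of $Z_1$ over $\Ks$. So $Z$ contains a dense open subset of $Z_1$, and hence an $\Fpb$-point. Then $A_1$ is isogenous to an abelian variety over $\Fpb$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
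Suppose that the theorem fails. For each $n$, choose $\theta_n$ and $x_n$ that violate one of the two inequalities with $C=n$. Put $s_n=\pi(x_n)$ and choose a $p'$-isogeny $\phi_n:A_0\to\cU_{s_n}$. Let $\theta$, $x$ and $s$ be the resulting $F$-points. Put $A=\cU_s$ and $W=\cW_\theta\cap A$. Multiplication by $\ell$ is injective on the geometric points of $W$.

\emph{Step 1. For some $m$, the set $W(F)\cap(x+p^mA(F))$ is finite.}
Put $A^\sharp=\bigcap_mp^mA(F)$, and let $X$ be the Zariski closure of $W(F)\cap(x+A^\sharp)$. By Lemma \ref{lem:trace}, we can apply Theorem \ref{thm:hrushovski} to $X-x$. So $X$ is a finite union of translates of abelian subvarieties.

If one of these had positive dimension, the constructible set $W$ would contain a dense open subset of it. Then $W$ would contain two points that differ by a point of order $\ell$, which is impossible. So $X$ is finite. The definable sets $W(F)\cap(x+p^mA(F))$ thus form a decreasing sequence with finite intersection. By $\aleph_1$-saturation, one of them is finite. We fix such an $m$.

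\emph{Step 2. The coset $x+p^mA(F)$ is definable with parameters of bounded height.}
Some multiple of $x_n$ by an integer prime to $p$ lies in $\phi_n(\Lambda(A_0))$. The group $\Lambda(A_0)\subset A_0(K)$ is finitely generated. So there is one point $\gamma_0\in\Lambda(A_0)$ such that
\begin{equation}\label{eq:class}
x_n\in\phi_n(\gamma_0)+p^m\cU_{s_n}(\Ks)\quad\text{for almost all }n.
\end{equation}
Choose a finite extension $K'$ of $\Ks$ and $\eta\in A_0(K')$ with $p^m\eta=\gamma_0$. The extension is purely inseparable, so $R=K'\otimes_{\Ks}K'$ is a local Artin ring with residue field $K'$. Choose $j$ so that the $(j+1)$-st power of its maximal ideal is zero.

Let $\eta_1,\eta_2\in A_0(R)$ be the images of $\eta$ under the two maps $K'\to R$. The point $\zeta=\eta_1-\eta_2$ reduces to the origin, so it is given by a homomorphism $P_0\to R$. The point $\phi_n(\zeta)$ is given by the composite of this homomorphism with $\phi_n^*$. It therefore depends only on
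\[ \beta_n=(s_n,\phi_n^*)\in\cH_j(L). \]
Put $\beta=(\beta_n)\in\cH_j(F)$. Let $E\subset F$ be generated over $K$ by affine coordinates of $\beta$ and $\theta$ and all their iterated images under the $\lambda_i$. Then $A$ and $W$ are defined over $E$. The point $\zeta'=(\phi_n(\zeta))$ of $A(R\otimes_{\Ks}F)$ lies in $A(R\otimes_{\Ks}\Es)$.

The field $F'=K'\otimes_{\Ks}F$ is the ultrapower of $K'$, and $F'\otimes_FF'=R\otimes_{\Ks}F$. With the same notation for the two pull-backs, consider
\[ T=\{y\in A(F');\ y_1-y_2=\zeta'\}. \]
This set contains $(\phi_n(\eta))$. By faithfully flat descent, it is a coset of $A(F)$. Hence \eqref{eq:class} gives
\[ p^mT=x+p^mA(F). \]
If we write elements of $F'$ in a $\Ks$-basis of $K'$, the left-hand side becomes a first-order definition in $F$ with parameters in $\Es$.

\emph{Step 3. Conclusion.}
By Steps 1 and 2, the point $x$ belongs to a finite set that is definable over $\Es$. By (A4), each affine coordinate of $x$ is a root of a monic polynomial over $E$. The coefficients are rational functions over $K$ in finitely many iterated $\lambda$-images of coordinates of $\beta$ and $\theta$.

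The same equations hold for $x_n$, $\beta_n$ and $\theta_n$, for almost all $n$. Their coefficients then lie in $L$. By Lemmas \ref{lem:lambda} and \ref{lem:jets}, they have height at most $C(1+h(\theta_n))$ with $C$ independent of $n$. So $[L(x_n):L]$ and $h(x_n)/(1+h(\theta_n))$ are bounded for almost all $n$. Together with \eqref{eq:tate}, this contradicts the choice of the $x_n$.
\end{proof}

\section{Application of Kummer theory}\label{sec:kummer}
We keep the notation of Section \ref{sec:heights}. The first lemma is an adelic form of a result of Zarhin; see \cite{Zar07}, and \cite{BP26} for a recent study of homotheties in characteristic $p$. We include a proof of the version that we need.

\begin{lem}\label{lem:homothety}
If $A_0$ has no simple factor of type IV, then it has homotheties.
\end{lem}

\begin{proof}
For $\ell\neq p$, let $G_\ell$ be the Zariski closure of the image of $\Gal(\Ks/K)$ in $\GL(T_\ell A_0\otimes\Q_\ell)$. Let $\Pi_\ell$ be the image of $\Gal(\Ks/K\Fpb)$ and $H_\ell$ its Zariski closure. After a finite extension of $K$, the following statements hold.
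\begin{itemize}
\item All $G_\ell$ are connected, and all $H_\ell$ are connected and semisimple \cite[Fact 3.3]{CHT17}.
\item The index of $\Pi_\ell$ in $H_\ell(\Q_\ell)\cap\GL(T_\ell A_0)$ is bounded independently of $\ell$. This is the weak maximality theorem of \cite{CHT17}.
\item The image of $\Gal(\Ks/K\Fpb)$ is open in $\prod_\ell\Pi_\ell$ \cite{BGP18}.
\end{itemize}
By (A3), $G_\ell$ is reductive and its center lies in the center of $\End(A_0)\otimes\overline{\Q}_\ell$. By hypothesis, the Rosati involution is trivial on the latter. As $G_\ell$ preserves the Weil pairing up to a scalar, every central element has scalar square. So the connected center of $G_\ell$ consists of scalars. Since $G_\ell/H_\ell$ is commutative, we get $G_\ell\subset\mathbb{G}_m\cdot H_\ell$.

Let $q$ be the order of the constant field of $K$, and let $\sigma\in\Gal(\Ks/K)$ lift the $q$-power Frobenius of $\Fpb$. It multiplies the Weil pairing by $q$. Hence $q^{-1}\sigma^2$ lies in $H_\ell(\Q_\ell)\cap\GL(T_\ell A_0)$ for every $\ell$. By the last two statements above, some power $q^{-c}\sigma^{2c}$ with $c\geq1$ is induced, for all $\ell$ at once, by an element of $\Gal(\Ks/K\Fpb)$. So the scalar $q^c$ lies in the Galois image.
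\end{proof}

For the rest of this section, let $\tau_0\in\Gal(\Ks/L)$ act on the prime-to-$p$ torsion of $A_0$ as an integer $a>1$. For $n$ prime to $p$, choose $\gamma^{(n)}\in B(\Ks)$ with $n\gamma^{(n)}=\gamma$, and put
\[ U_n=\{\tau\gamma^{(n)}-\gamma^{(n)};\ \tau\in\Gal(\Ks/K_\infty)\}. \]
This is a subgroup of $B[n]$, stable under $\Gal(\Ks/K)$.

\begin{lem}\label{lem:kummer}
There is an integer $e\geq1$ such that $eB[n]\subset U_n$ for all $n$ prime to $p$.
\end{lem}

\begin{proof}
Let $q_n:B\to B_n=B/U_n$ be the quotient map, and define $\pi_n:B_n\to B$ by $\pi_nq_n=[n]$. Then also $q_n\pi_n=[n]$. The point $y=q_n(\gamma^{(n)})$ is rational over $K_\infty$, and $\pi_n(y)=\gamma$.

Put $z=ay-\tau_0y$. The image of $\tau_0$ in $\Gal(K_\infty/K)$ is central. For $\tau$ in this group, $\tau y-y$ is killed by $n$, so
\[ \tau z-z=(a-\tau_0)(\tau y-y)=0. \]
Thus $z\in B_n(K)$. Moreover $\pi_n(z)=(a-1)\gamma$, and so $nz=(a-1)q_n(\gamma)$.

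It follows that $z$ is torsion in $B_n(K)/\Hom_K(B,B_n)(\gamma)$. By (A3), these groups are finitely generated and fall into finitely many isomorphism classes. So there is $c\geq1$, independent of $n$, with $cz=u(\gamma)$ for some $u\in\Hom_K(B,B_n)$. Put $e=c(a-1)$. Then $\pi_nu(\gamma)=e\gamma$, and hence $\pi_nu=[e]$. Therefore $eq_n=nu$, which kills $B[n]$.
\end{proof}

\begin{prop}\label{prop:kummer}
For every $D\geq1$ there is $M\geq1$ such that $Mx\in\cU_\Lambda$ for all $x\in\cU_{\Lambda'}$ with $[L(x):L]\leq D$.
\end{prop}

\begin{proof}
Let $s=\pi(x)$, and write $nx=f(\gamma)$ with $f\in\Hom(B,\cU_s)$ and $n$ prime to $p$. Then $x-f(\gamma^{(n)})$ is killed by $n$, so it is rational over $K_\infty$. By Lemma \ref{lem:rational}, the conjugates of $x$ over $K_\infty$ form the set $x+f(U_n)$. So $f(U_n)$ has order at most $D$.

By Lemma \ref{lem:kummer}, the homomorphism $D!\,ef$ kills $B[n]$. It therefore equals $nf'$ for some $f'\in\Hom(B,\cU_s)$. The point $y=D!\,ex-f'(\gamma)$ is killed by $n$ and has degree at most $D$ over $L$. So $\tau_0^{D!}$ fixes $y$, and $(a^{D!}-1)y=0$. We can take $M=(a^{D!}-1)D!\,e$.
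\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
For $f\in\Hom(B,\cU_s)$, write $f^*\rho_s=f^\vee\rho_sf\in\Hom(B,B^\vee)$. It vanishes only if $f=0$. Fix a norm on $\Hom(B,B^\vee)\otimes\R$.

\begin{lem}\label{lem:lower}
There is $\varepsilon>0$ such that $\hh(f(\gamma))\geq\varepsilon\lVert f^*\rho_s\rVert$ for all $s\in\cM(L)$ and all $f\in\Hom(B,\cU_s)$.
\end{lem}

\begin{proof}
Fix a polarization $\rho$ of $B$, with Rosati involution $\dagger$. The element $\rho^{-1}f^*\rho_s$ of $\End(B)\otimes\R$ is symmetric and positive semidefinite. So it equals $u^\dagger u$ for some $u\in\End(B)\otimes\R$, and
\[ \hh(f(\gamma))=\langle\gamma,f^*\rho_s(\gamma)\rangle=\langle u(\gamma),\rho u(\gamma)\rangle. \]
Since $\Z\gamma$ is dense in $B$, the map $u\mapsto u(\gamma)$ embeds $\End(B)\otimes\R$ into $B(K)\otimes\R$. The right-hand side is thus a positive definite quadratic form in $u$. It dominates a positive multiple of $\lVert\rho u^\dagger u\rVert$.
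\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core}]
Take $\cW\subset\cV$ as in Lemma \ref{lem:injective}, and choose $K$ so that $\cW$ is defined over it. By Theorem \ref{thm:height} with $\nu=0$, the points of $\cW\cap\cU_{\Lambda'}$ have bounded N\'eron--Tate height and bounded degree over $L$. Put $M=1$ in the first case of the proposition. In the second case, take $M$ from Proposition \ref{prop:kummer}.

In both cases, a dense set of points $x\in\cV$ satisfies $Mx=f(\gamma)$ for some $f\in\Hom(B,\cU_{\pi(x)})$, with $\hh(f(\gamma))$ bounded. By Lemma \ref{lem:lower}, $f^*\rho_{\pi(x)}$ lies in a finite subset $\Phi$ of the lattice $\Hom(B,B^\vee)$.

The pairs $(s,f)$ with $f^*\rho_s\in\Phi$ form a scheme of finite type over $\cM_\Omega$, because the graphs of these $f$ have finitely many Hilbert polynomials. Hence the condition that $Mx=f(\gamma)$ for some such $f$ is constructible on $\cV$. It holds on a dense set, and so it holds at the generic point of $\cV$. By (A1), the resulting homomorphism $B\to\cU_\xi$ is defined over the algebraic closure of the function field of $\pi(\cV)$. The generic point of $\cV$ is thus algebraic over that function field. So $\cV_\xi$ is finite and $M\cV_\xi\subset\Lambda(\cU_\xi)$.
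\end{proof}

Theorem \ref{thm:main} now follows from Proposition \ref{prop:reduction}. Theorem \ref{thm:first} follows from it and Lemma \ref{lem:homothety}.

\begin{proof}[Proof of Corollary \ref{cor:product}]
The abelian scheme $\cU_\Omega\times A_1\to\cM_\Omega$ has maximal variation by (A2). Embed $\cV$ in it by the zero section of $\cU$, and apply Theorem \ref{thm:first} to $A_0\times A_1$ and $\{0\}\times\Gamma$. Now project $\cV_\xi$ to $A_1$. Abelian subvarieties, torsion points and the image of the trace all project to objects defined over $\Omega$. So each component of $\cV_\xi$ is a coset in $A_1$ defined over $\Omega$. The components are conjugate, so there is only one.
\end{proof}

\section{Proof of Theorem \ref{thm:all}}\label{sec:all}
Put $\cA=\cE^g_\Omega$. After enlarging $\Gamma$, we may assume that $\Gamma=\Gamma_1^g$ with $\Gamma_1\subset E_0$ of finite $p'$-rank.

The curve $E_0$ is ordinary and $\End(E_0)=\Z$. If $\cE_s$ is isogenous to $E_0$, the kernel of a generator of $\Hom(E_0,\cE_s)$ does not contain $E_0[p]$. So this generator is a $p'$-isogeny followed by a power of Frobenius or of Verschiebung. On points, the $m$-th power of Verschiebung is $y\mapsto\Fr^{-m}(p^my)$. The set considered in the theorem is therefore contained in $\bigcup_{m\in\Z}\Sigma_m$, where
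\[ \Sigma_m=\Fr^m(\cA_\Gamma),\qquad\Sigma_{-m}=\Fr^{-m}(p^m\cA_\Gamma)\qquad(m\geq0). \]

The generic fibers of $\cA$ have trace zero, and $\Fr$ preserves the types (i) and (ii). By Theorem \ref{thm:first}, every irreducible subvariety in which a single $\Sigma_m$ is dense is of type (i) or (ii). We may thus assume that no $\cV\cap\Sigma_m$ is dense in $\cV$. Two cases remain.

\emph{Case 1. The set $\cV\cap\bigcup_{m\geq m_0}\Sigma_m$ is dense in $\cV$ for every $m_0$.}
For a suitable finitely generated field $K$ we have $\cA_\Gamma\subset\cE^g(\Ks)$. So $\cV$ has a dense set of points over $(\Ks)^{p^{m_0}}$, for every $m_0\geq0$. Its minimal field of definition lies in the intersection of these fields, which is $\Fpb$. Hence $\Fr^d(\cV)=\cV$ for some $d\geq1$, and
\[ \cV\cap\Sigma_{m+di}=\Fr^{di}(\cV\cap\Sigma_m)\qquad(m,i\geq0). \]
The closures of the sets $\cV\cap\Sigma_m$ with $0\leq m<d$ have finitely many components. As $\cV$ is irreducible, it is the closure of $\bigcup_i\Fr^{di}(Z)$ for one such component $Z$. If $Z$ is of type (i), then $\cV$ is of type (iii). If $Z$ is of type (ii), it is defined over $\Fpb$. The union is then finite, and $\cV$ is of type (ii).

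\emph{Case 2. The set $\cV\cap\bigcup_{m\geq m_0}\Sigma_{-m}$ is dense in $\cV$ for every $m_0$.}
As in Section \ref{sec:reduction}, choose $B\subset E_0^r$, $\gamma$ and $e$ with $e\Gamma_1\subset\Lambda'(E_0)$. All abelian subvarieties of $\cA_\xi$ are cut out by integer matrices. So there is a surjection $q:\cE^g\to\cE^{g'}$, given by an integer matrix divisible by $e$, whose kernel has the same reduced identity component as the stabilizer of each component of $\cV_\xi$. It suffices to show that $q(\cV)$ consists of torsion points of bounded order. We may assume that $g'\geq1$.

Map $\cE^{g'}$ to the universal family $\cU$ of relative dimension $g'$; this map commutes with $\Fr$. The closure $\cV'$ of the image of $q(\cV)$ is non-degenerate. Let $\cW\subset\cV'$ be as in Lemma \ref{lem:injective}. We use Sections \ref{sec:heights} and \ref{sec:kummer} with $A_0=E_0^{g'}$, and with $K$ so large that $\cW$ is defined over it. For every $m_0$, a dense set of points $x\in\cW$ satisfies
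\[ z:=\Fr^m(x)=p^my\quad\text{for some $m\geq m_0$ and some }y\in\cU_{\Lambda'}. \]

Let $\theta\in K^\nu$ be the vector of coefficients of equations and inequations for $\cW$. Raising its entries to the power $p^m$ gives such a vector for $\Fr^m(\cW)$, of height $p^mh(\theta)$. Injectivity of multiplication by $\ell$ is a constructible condition on the coefficients. So Theorem \ref{thm:height} applies to all the sets $\Fr^m(\cW)$ at once, and gives
\[ [L(z):L]\leq C,\qquad\hh(z)\leq Cp^m, \]
with $C$ independent of $m$ and $x$.

By Proposition \ref{prop:kummer}, $Mz=f(\gamma)$ for a fixed $M$ and some homomorphism $f$. We also have $ny=f_1(\gamma)$ for some $f_1$ and some $n$ prime to $p$. Hence $nf=Mp^mf_1$, and so $f=p^mf_2$ for a homomorphism $f_2$. It satisfies
\[ \hh(f_2(\gamma))=M^2p^{-2m}\hh(z)\leq CM^2p^{-m}. \]
If $m_0$ is large, Lemma \ref{lem:lower} forces $f_2=0$. Then $Mz=0$, and so $Mx=0$. Thus $M$ kills $\cV'$, and $\cV$ is of type (i) or (ii). \qed

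\appendix
\section{Hrushovski's theorem}\label{sec:appendix}
We need the structural statement that underlies Hrushovski's proof of the Mordell--Lang conjecture, rather than its consequence for groups of finite rank.

\begin{thm}[Hrushovski]\label{thm:hrushovski}
Let $F$ be an $\aleph_1$-saturated separably closed field of characteristic $p$ with $1<[F:F^p]<\infty$, and put $k=\bigcap_mF^{p^m}$. Let $A$ be an abelian variety over $F$, no simple factor of which is isogenous to an abelian variety defined over $k$. Put $A^\sharp=\bigcap_mp^mA(F)$. For every subvariety $X\subset A$ defined over $F$, the set $X(F)\cap A^\sharp$ is a finite union of cosets of subgroups.
\end{thm}

\begin{proof}
See Sections 2 and 6 of \cite{Hru96}, and also \cite{BD02} and the end of Section 2 of \cite{BBP16}. For simple $A$, the dichotomy theorem for thin minimal types shows that either $A^\sharp$ is one-based or $A$ is isogenous to an abelian variety over $k$. In general $A^\sharp$ is the sum of the groups attached to simple abelian subvarieties, so it is one-based under our hypothesis. By \cite{HP87}, its relatively definable subsets are finite Boolean combinations of cosets. For the trace of a Zariski closed set, this gives a finite union of cosets.
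\end{proof}

\begin{thebibliography}{99}

\bibitem{AV92} D. Abramovich and J. F. Voloch, \emph{Toward a proof of the Mordell--Lang conjecture in characteristic $p$}, Internat. Math. Res. Notices (1992), no. 5.

\bibitem{Bal20} G. Baldi, \emph{On a conjecture of Buium and Poonen}, Ann. Inst. Fourier 70 (2020).

\bibitem{BP26} F. Baril Boudreau and S. Petersen, \emph{Abelian varieties with homotheties}, arXiv:2611.22466.

\bibitem{BBP16} F. Benoist, E. Bouscaren and A. Pillay, \emph{On function field Mordell--Lang and Manin--Mumford}, J. Math. Log. 16 (2016).

\bibitem{BGP18} G. B\"ockle, W. Gajda and S. Petersen, \emph{Independence of $\ell$-adic representations of geometric Galois groups}, J. Reine Angew. Math. 736 (2018).

\bibitem{BLR90} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron Models}, Springer, 1990.

\bibitem{BD02} E. Bouscaren and F. Delon, \emph{Minimal groups in separably closed fields}, J. Symbolic Logic 67 (2002).

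\bibitem{Bui92} A. Buium, \emph{Intersections in jet spaces and a conjecture of S. Lang}, Ann. of Math. 136 (1992).

\bibitem{CHT17} A. Cadoret, C.-Y. Hui and A. Tamagawa, \emph{Geometric monodromy -- semisimplicity and maximality}, Ann. of Math. 186 (2017).

\bibitem{Con06} B. Conrad, \emph{Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem}, Enseign. Math. 52 (2006).

\bibitem{Del98} F. Delon, \emph{Separably closed fields}, in: Model Theory and Algebraic Geometry, Lecture Notes in Math. 1696, Springer, 1998.

\bibitem{Dil20} G. A. Dill, \emph{Unlikely intersections with isogeny orbits in a product of elliptic schemes}, Math. Ann. 377 (2020); arXiv:1902.01323.

\bibitem{Dil21} G. A. Dill, \emph{Unlikely intersections between isogeny orbits and curves}, J. Eur. Math. Soc. 23 (2021).

\bibitem{FC90} G. Faltings and C.-L. Chai, \emph{Degeneration of Abelian Varieties}, Springer, 1990.

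\bibitem{Gao17} Z. Gao, \emph{A special point problem of Andr\'e--Pink--Zannier in the universal family of abelian varieties}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017).

\bibitem{Hin88} M. Hindry, \emph{Autour d'une conjecture de Serge Lang}, Invent. Math. 94 (1988).

\bibitem{Hru96} E. Hrushovski, \emph{The Mordell--Lang conjecture for function fields}, J. Amer. Math. Soc. 9 (1996).

\bibitem{HP87} E. Hrushovski and A. Pillay, \emph{Weakly normal groups}, in: Logic Colloquium '85, North-Holland, 1987.

\bibitem{Lan83} S. Lang, \emph{Fundamentals of Diophantine Geometry}, Springer, 1983.

\bibitem{LOZ96} H. W. Lenstra, F. Oort and Yu. G. Zarhin, \emph{Abelian subvarieties}, J. Algebra 180 (1996).

\bibitem{Pin05} R. Pink, \emph{A combination of the conjectures of Mordell--Lang and Andr\'e--Oort}, in: Geometric Methods in Algebra and Number Theory, Birkh\"auser, 2005.

\bibitem{Rib79} K. A. Ribet, \emph{Kummer theory on extensions of abelian varieties by tori}, Duke Math. J. 46 (1979).

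\bibitem{Ric26} R. Richard, \emph{Pink and mixed Hybrid Conjecture for $\mathcal{A}_g$}, arXiv:2612.15064.

\bibitem{RY26} R. Richard and A. Yafaev, \emph{Hybrid Conjecture in a Mixed Shimura variety}, arXiv:2604.23376.

\bibitem{Sil92} A. Silverberg, \emph{Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra 77 (1992).

\bibitem{Sil83} J. H. Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. Reine Angew. Math. 342 (1983).

\bibitem{Zar07} Yu. G. Zarhin, \emph{Abelian varieties without homotheties}, Math. Res. Lett. 14 (2007).

\bibitem{Zar14} Yu. G. Zarhin, \emph{Abelian varieties over fields of finite characteristic}, Cent. Eur. J. Math. 12 (2014).

\end{thebibliography}
\end{document}
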